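\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\G{{\mathcal G}}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\hb}{\widehat\beta}
\newcommand{\off}{\text{ off }}

\begin{document}

\title{A third-order phase transition in random cubical homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60K35, 60D05, 82B27, 82B43}
\keywords{Random topology, Cubical homology, Betti number, Sykes--Essam singularity, Triangle condition}

\begin{abstract}
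This paper determines the critical behavior of the limiting Betti numbers of Bernoulli random cubical sets of dimension or codimension one in $\R^d$, $d\ge11$. For the one-dimensional model, we prove that $\hb_0(t)$ equals a cubic polynomial plus $(A+o(1))(t-t_c)_+^3+o(|t-t_c|^3)$ near the percolation threshold $t_c$, and we give a formula for the constant $A>0$. Thus the number of clusters per vertex is twice but not three times differentiable at $t_c$, which establishes in these dimensions the singularity postulated by Sykes and Essam in 1964. We also prove that the percolation probability has a right derivative at $t_c$, and that the incipient infinite cluster is unique. The only high-dimensional input is the triangle condition.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Random cubical sets are a basic model for noise in digital images, and their Betti numbers count the components and holes created by this noise. Hiraoka and Tsunoda \cite{ht} proved that the $q$-th Betti number per unit volume converges to a deterministic function $\hb_q(t)$ of the filtration parameter, which is continuous when the marginal distributions are. They ended their paper by asking for an explicit expression for it. The same random sets undergo percolation transitions, and a recurring question in random topology is how these transitions are reflected in averaged topological invariants (e.g., \cite{bs,dks}).

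In its simplest case this question is much older. For the Bernoulli model built from edges, $\hb_0(t)$ is the number of clusters per vertex in bond percolation, which plays the role of the free energy. Sykes and Essam \cite{se} derived planar percolation thresholds from the assumption that this function is singular exactly at the threshold $t_c$. Their values were later confirmed by other methods, which left the assumption itself unproved. The conjecture on $\Z^d$ is that $\hb_0$ is twice but not three times differentiable at $t_c$, and that the associated exponent $\alpha$ equals $-1$ in high dimensions; see \cite[Chapters 4, 9 and 10]{g}.

In this paper, we prove this conjecture for all $d\ge11$ and identify the leading singular term (Theorem \ref{main}). Its coefficient is expressed through the critical amplitudes of the mean cluster size and of the percolation probability, whose existence is part of the result. The singular term appears on the supercritical side, where the two-point function does not decay and diagrammatic bounds are not directly available. We therefore compute the scaling limit of the cluster size distribution on the subcritical side, and carry it across $t_c$ by analytic continuation in $t$. The subcritical computation rests on a uniqueness theorem for the local shape of large clusters.

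Let us compare these results with earlier work. The function $\hb_0$ is $C^1$ in all dimensions \cite{akn}, is $C^2$ in the plane \cite{k}, and is analytic away from $t_c$ (see \cite{gp}). Yang and Zhang \cite{yz} showed that its left derivative of any given order is finite at $t_c$ when $d$ is large. These are all regularity statements. A singularity for site percolation on the triangular lattice is announced in \cite{z}, but we know of no previous proof of one for bond percolation on any $\Z^d$. The triangle condition is known to determine the exponents $\gamma,\beta,\delta$ up to constant factors \cite{an,ba}, and we use the method of these papers for making clusters avoid each other. The lace expansion gives the sharp asymptotics of the critical magnetization \cite{hs00} and the incipient infinite cluster \cite{hj} for large $d$. A construction of the latter from two-point function asymptotics is given in \cite{cchs}, and \cite{ccfk} contains recent sharp asymptotics at $t_c$. Sections \ref{sec:iic} and \ref{sec:sub} overlap with this line of work, but need only the triangle condition. Our use of differential equations for the moments of the cluster size follows Hutchcroft's treatment of long-range percolation \cite{h}.

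Section \ref{sec:model} introduces the model and states the results. The uniqueness theorem is proved in Section \ref{sec:iic} and the subcritical scaling limit in Section \ref{sec:sub}. Section \ref{sec:sing} derives the singularity, Section \ref{sec:theta} treats the percolation probability, and Section \ref{sec:concl} lists what remains open.

\section{Model and main results}\label{sec:model}

\subsection{Random cubical set}
Fix $1\le k<d$ and give the $k$-dimensional elementary cubes $Q$ of $\R^d$ independent uniform labels $\omega_Q\in[0,1]$. For $0<t<1$, the {\em Bernoulli random cubical set} $X(t)$ is the union of the $(k-1)$-skeleton of $\Z^d$ and the cubes with $\omega_Q\le t$. Let $\La_n=[-n,n]^d$. By \cite{ht}, the limit
\[
\hb_q(t)=\lim_{n\to\infty}|\La_n|^{-1}\beta_q(X(t)\cap\La_n)
\]
exists almost surely and is non-random.

\begin{example}\label{ex1}
For $k=1$, the set $X(t)$ is bond percolation with parameter $t$. Denote its law by $P_t$, its threshold by $t_c$, and the open cluster of $x$ by $C(x)$. Write $|C(x)|$ for the number of vertices, and put
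\[
\kappa(t)=E_t\big[|C(0)|^{-1}\big].
\]
Then $\hb_0(t)=\kappa(t)$ \cite[Chapter 4]{g}, and Euler's formula gives $\hb_1(t)=\kappa(t)+dt-1$. Since all $0$-dimensional classes are born at time $0$, the function $-\kappa'$ is the limiting density of death times in the $0$-th persistent homology.
\end{example}

\begin{example}\label{ex2}
For $k=d-1$, the components of $\R^d\setminus X(t)$ are the clusters of a dual bond percolation with parameter $1-t$. Alexander duality and Euler's formula give $\hb_{d-1}(t)=\kappa(1-t)$ and $\hb_{d-2}(t)=\kappa(1-t)+d(1-t)-1$.
\end{example}

\subsection{Triangle condition}
From now on we work with bond percolation. Let
\[
\theta(t)=P_t(0\lr\infty),\qquad \chi_j(t)=E_t[|C(0)|^j],\qquad \tau_t(x)=P_t(0\lr x),
\]
and write $\chi=\chi_1$ and $\tau=\tau_{t_c}$. Convolution powers are denoted by $\tau^{*j}$. {\em Throughout the paper we assume the triangle condition}
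\begin{equation}\label{T}
\tau^{*3}(0)<\infty .
\end{equation}
It was proved for large $d$ in \cite{hs90} and for all $d\ge11$ in \cite{fh}.

For $h>0$, let the {\em ghost set} $\G$ contain each vertex independently with probability $1-e^{-h}$. The joint law is $P_{t,h}$, and the {\em magnetization} is
\[
M=M(t,h)=P_{t,h}(0\lr\G)=1-E_t[e^{-h|C(0)|}].
\]
A connection or a cluster {\em off} $K$ is one in the lattice with the vertices of $K$ deleted. The symbol $\circ$ denotes disjoint occurrence, $|x|$ is the $\ell^1$ norm, and $\mathbf e$ is a fixed neighbor of $0$. The positive constants $c,C$ may change from line to line. We use the following known results.

\begin{proposition}\label{known}
Under \eqref{T}, the following statements hold.
\begin{enumerate}
\item \cite{an} For $t<t_c$, we have $c\le(t_c-t)\chi(t)\le C$ and $\chi_j\le(2j-3)!!\,\chi^{2j-1}$, and the Fourier transform $\widehat\tau_t$ is nonnegative.
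\item \cite{ba} We have $M(t_c,h)\le C\sqrt h$, and hence $\theta(t_c)=0$. The function $\tau^{*3}$ is bounded and tends to $0$ at infinity.
\item \cite{ab}, \cite[Section 5.3]{g} The function $M$ is $C^1$ on $(0,1)\times(0,\infty)$, and $(1-t)\partial_tM\le2dM\partial_hM$.
\item \cite[Chapters 6 and 8]{g} The function $\kappa$ is $C^\infty$ on $(0,1)\setminus\{t_c\}$.
\end{enumerate}
\end{proposition}

We record some consequences. If $0\lr x$ and $0\lr\G$, then $\{0\lr v\}\circ\{v\lr x\}\circ\{v\lr\G\}$ occurs for some $v$. The BK inequality thus gives the tree-graph bound
\begin{equation}\label{tree}
P_{t,h}(0\lr x,\ 0\lr\G)\le\tau^{*2}(x)M,\qquad t\le t_c .
\end{equation}
For $t<t_c$, the Hausdorff--Young inequality gives $\|\tau_t^{*2}\|_3\le\|\widehat\tau_t^{\,2}\|_{3/2}=\tau_t^{*3}(0)^{2/3}$. Letting $t\uparrow t_c$, we obtain
\begin{equation}\label{theta}
\sum_x\tau^{*2}(x)^3<\infty .
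\end{equation}
Next, fix $t_c<t\le(1+t_c)/2$ and $h>0$, and define $H(s)$ on $[t_c,t]$ by $M(s,H(s))=M(t,h)$. By (3), $H'\ge-CM(t,h)$. Hence (2) gives $M(t,h)^2\le CH(t_c)\le C(h+(t-t_c)M(t,h))$, and so
\begin{equation}\label{Mbound}
M(t,h)\le C\big(\sqrt h+(t-t_c)_+\big),\qquad t\le(1+t_c)/2 .
\end{equation}
Finally, by the Harris inequality, shifting the argument of $\tau$ by a unit vector changes its value by at most a constant factor.

\subsection{Main results}
Our first result describes the limiting Betti number of Example \ref{ex1} near the threshold.

\begin{theorem}\label{main}
Assume \eqref{T}, as holds for every $d\ge11$. Then the limits
\[
\Ga=\lim_{t\uparrow t_c}(t_c-t)\chi(t),\qquad B=\lim_{t\downarrow t_c}\frac{\theta(t)}{t-t_c}
\]
exist in $(0,\infty)$. The restriction of $\kappa=\hb_0$ to $[0,t_c]$ is $C^3$. If $\Pi$ is its third-order Taylor polynomial at $t_c$, then, as $t\to t_c$,
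\begin{align}
\kappa(t)&=\Pi(t)+\frac{B^2}{6\Ga}(t-t_c)_+^3+o(|t-t_c|^3),\label{exp0}\\
\kappa'(t)&=\Pi'(t)+\frac{B^2}{2\Ga}(t-t_c)_+^2+o(|t-t_c|^2).\label{exp1}
\end{align}
\end{theorem}

\begin{corollary}\label{cor}
Let $d\ge11$. The limiting Betti numbers in Examples \ref{ex1} and \ref{ex2} are twice differentiable on $(0,1)$. They fail to be three times differentiable at exactly one point, which is $t_c$ for $k=1$ and $1-t_c$ for $k=d-1$.
\end{corollary}

\begin{proof}
By \eqref{exp1}, $\kappa'$ is differentiable at $t_c$ but has no second-order Taylor expansion there. Proposition \ref{known}(4) covers the other points.
\end{proof}

Theorem \ref{main} will be deduced from the following equation of state, which holds on both sides of the threshold.

\begin{theorem}\label{eos}
For all $x\in\R$ and $y>0$, the quantity $\delta^{-1}M(t_c+x\delta,y\delta^2)$ converges as $\delta\downarrow0$ to the positive root $m$ of $m(m-Bx)=B\Ga y$.
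\end{theorem}

To state the last result, call a measure $\mu$ on bond configurations {\em incipient} if it has the following properties.
\begin{itemize}
\item {\em Stationarity}: $\mu$ is translation invariant.
\item {\em Normalization}: $\mu$-almost every configuration has an infinite cluster, and $\mu(0\lr\infty)=1$.
\item {\em Product property}: for every finite set $F$ of edges, $\mu$ is the product of $P_{t_c}$ on $F$ and a measure on the remaining edges.
\end{itemize}
Such a measure is $\sigma$-finite, but is not required to be finite.

\begin{theorem}\label{iic}
There is exactly one incipient measure $\mu$. For every event $E$ depending on finitely many edges,
\[
P_{t,h}(E\mid0\lr\G)\to\mu(E,\ 0\lr\infty)
\]
as $t\to t_c$ and $h\downarrow0$ in any manner.
\end{theorem}

\begin{remark}
The coefficient in \eqref{exp0} agrees with the classical calculation for the random graph $G(n,t/n)$. There $t_c=1$, $\Ga=1$ and $B=2$, and the limiting number of components per vertex is $1-t/2+\frac23(t-1)_+^3+O(|t-1|^4)$.
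\end{remark}

\section{Uniqueness of the incipient measure}\label{sec:iic}
This section proves Theorem \ref{iic}. For an incipient measure $\mu$ and finite vertex sets $K$ and $A$, put
\[
u_K(A)=\mu(A\lr\infty\off K).
\]

\begin{lemma}\label{basic}
Let $\mu$ be incipient. On $\{0\lr\infty\}$, given the graph $C(0)$, the edges not touching it have law $P_{t_c}$. The infinite cluster is $\mu$-almost everywhere unique. For vertices $b,b'$ and finite sets $K\subset K'$,
\begin{gather}
0\le u_K(b)-u_{K'}(b)\le\sum_{x\in K'\setminus K}\tau(x-b),\label{ulip}\\
\mu(b\lr\infty,\ b'\lr\infty)\le\tau^{*2}(b-b').\label{upair}
\end{gather}
\end{lemma}

\begin{proof}
Let $F$ be a finite set of edges. The event that $C(0)$ is infinite and does not touch $F$ is determined by the edges outside $F$, and on this event so is $C(0)$. The product property gives the first assertion. The second follows from $\theta(t_c)=0$ and stationarity.

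If $E$ is an increasing event depending only on $F$, we may fix the edges outside $F$ and apply the BK inequality in $F$. This gives $\mu(E\circ\{x\lr\infty\})\le P_{t_c}(E)$, and the bound extends to increasing unions of such events. For \eqref{ulip}, apply it to $E=\{b\lr x\}$. For \eqref{upair}, use uniqueness, apply it to $E=\{b\lr x\}\circ\{b'\lr x\}$, and sum over $x$.
\end{proof}

\begin{lemma}\label{nonsing}
Two incipient measures $\mu_1,\mu_2$ cannot be mutually singular.
\end{lemma}

\begin{proof}
We show that the finite pieces which can be cut from the infinite cluster by closing one edge have overlapping laws under the two measures. Let $0<h\le1$, and put $M=M(t_c,h)$, $\lambda=t_c/(1-t_c)$ and $f(n)=(1-e^{-hn})/n$. The function $f$ is decreasing and at most $h$. Since $\chi(t_c)=\infty$, we have $h=o(M)$ as $h\downarrow0$.

On $\{0\lr\infty\}$, call an open oriented edge $(a,b)$ a {\em cut} if, after it is closed, the cluster $K_{ab}$ of $0$ is finite and contains $a$. The graphs $K_{ab}$ are nested. Put
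\[
Z=\sum_{\text{cuts }(a,b)}f(|K_{ab}|),
\]
with $Z=0$ when $0\not\lr\infty$. For a finite connected graph $K\ni0$, let $\pi(K)=P_{t_c}(C(0)=K)$, so that $\sum_K\pi(K)|K|f(|K|)=M$. For adjacent vertices $a\in K$ and $b\notin K$, the product property gives
\begin{equation}\label{cut}
\mu_i\big((a,b)\text{ is a cut},\ K_{ab}=K\big)=\lambda\,\pi(K)\,u^i_K(b).
\end{equation}
As $u^i_K(b)\le1$, we have $\int Z\,d\mu_i\le2d\lambda M$.

For two distinct cuts with $K_{ab}\subset K_{a'b'}$, the piece $K'=K_{a'b'}\setminus K_{ab}$ is the cluster of $b$ off $K_{ab}$ after $(a',b')$ is closed. Bound $f(|K_{a'b'}|)$ by $f(|K'|)$ and use the product property again. The sum over $(K',a',b')$ contributes a factor of at most $2d\lambda P_{t_c,h}(b\lr\G\off K_{ab})\le2d\lambda M$. Therefore
\begin{equation}\label{Z2}
\int Z^2\,d\mu_i\le2d\lambda hM+2(2d\lambda M)^2\le CM^2 .
\end{equation}

Let $\phi_K=\min(u^1_K,u^2_K)$. We claim that, with $c$ independent of $h$,
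\begin{equation}\label{overlap}
\sum_K\pi(K)f(|K|)\sum_{a\in K,\ b\notin K,\ a\sim b}\phi_K(b)\ge cM .
\end{equation}
Fix $x$ with $\tau^{*3}(x)\le1/8$. By \eqref{ulip} and \eqref{tree},
\[
E_{t_c}\big[(1-e^{-h|C(0)|})(1-u^i_{C(0)}(x))\big]\le\tau^{*3}(x)M\le M/8 .
\]
Since $\pi(K)=\pi(K-v)$ for $v\in K$, Markov's inequality yields
\begin{multline*}
\sum_K\pi(K)f(|K|)\,\#\{v\in K:\phi_K(v+x)\ge\tfrac12\}\\
=E_{t_c}\big[1-e^{-h|C(0)|};\ \phi_{C(0)}(x)\ge\tfrac12\big]\ge M/2 .
\end{multline*}
For each $v$ counted here, follow a shortest lattice path from $v+x$ to $v$. Let $a$ be its first vertex in $K$ and $b$ the preceding one. Requiring the segment from $v+x$ to $b$ to be open shows that $\phi_K(b)\ge t_c^{|x|}/2$. Each pair $(a,b)$ arises from at most $(2|x|+1)^d$ vertices $v$, and \eqref{overlap} follows.

Suppose now that $\mu_1$ and $\mu_2$ are mutually singular. By the first assertion of Lemma \ref{basic}, the two laws of $C(0)$ on $\{0\lr\infty\}$ are also mutually singular. Hence, for any $\eta>0$, there are $R$ and an event $E$, determined by the ball of radius $R$ about $0$ in the graph $C(0)$, such that
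\[
\mu_1(E,\ 0\lr\infty)\le\eta,\qquad\mu_2(E^c,\ 0\lr\infty)\le\eta .
\]
If $|a|>R$, this ball is the same in $K_{ab}$ as in $C(0)$. The terms of \eqref{overlap} with $|a|\le R$ sum to at most $C_Rh$. Thus \eqref{cut}, \eqref{overlap}, the Cauchy--Schwarz inequality and \eqref{Z2} give
\[
cM-C_Rh\le\int_EZ\,d\mu_1+\int_{E^c}Z\,d\mu_2\le C\sqrt\eta\,M .
\]
Dividing by $M$ and letting $h\downarrow0$ and then $\eta\downarrow0$, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iic}]
The product property says precisely that flipping an edge from closed to open multiplies the measure by $t_c/(1-t_c)$. If $\mu$ and $\mu'$ are incipient, the density $d\mu/d(\mu+\mu')$ is therefore invariant under flips, as well as under translations. So the positive and negative parts of $\mu-\mu'$ are stationary and have the product property. They give the same mass to $\{0\lr\infty\}$. If this mass were positive, normalizing them would contradict Lemma \ref{nonsing}. Hence it is zero, and $\mu=\mu'$ by stationarity.

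Next take any sequence $(t,h)\to(t_c,0)$. Then $h/M\to0$, because $\liminf M/h\ge E_{t_c}[|C(0)|\wedge n]$ for every $n$. For a finite vertex set $S$, the measure $M^{-1}P_{t,h}(\,\cdot\,,S\lr\G)$ on bond configurations has mass at most $|S|$. Along a subsequence it converges weakly to a measure $\mu^S$, for every $S$. Since $P_{t,h}(S\lr\G,\ S\not\lr\partial\La_R)\le C_Rh$, the measure $\mu^S$ is carried by $\{S\lr\infty\}$. For $S\subset S'$, the BK inequality gives
\[
P_{t,h}(S\lr\partial\La_R,\ S\not\lr\G,\ S'\lr\G)\le P_t(S\lr\partial\La_R)\,|S'|M .
\]
As $\theta(t_c)=0$, it follows that $\mu^S$ is the restriction of $\mu^{S'}$ to $\{S\lr\infty\}$. The increasing limit $\mu$ of the $\mu^S$ is stationary and satisfies the normalization. It has the product property because $\{S\lr\G\}$ does not depend on the edges with both endpoints in $S$. Every subsequential limit is thus the unique incipient measure, which completes the proof of Theorem \ref{iic}.
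\end{proof}

Let $K$ be finite and let $E$ depend on finitely many edges, none touching $K$. Applying Theorem \ref{iic} to the event that $E$ occurs and all edges touching $K$ are closed, we also get
\begin{equation}\label{offK}
M^{-1}P_{t,h}(E,\ b\lr\G\off K)\to\mu(E,\ b\lr\infty\off K).
\end{equation}

\section{Subcritical scaling limit}\label{sec:sub}
In this section $t<t_c$. For a finite vertex set $K$ and vertices $b_1,\dots,b_r$, let $C_i$ be the cluster of $b_i$ off $K$, which is empty if $b_i\in K$. Define
\[
D_r(K;b_1,\dots,b_r)=M^{-r}P_{t,h}(C_1,\dots,C_r\text{ are distinct and all meet }\G).
\]
The BK inequality gives $D_r\le1$. At $h=0$ we define $D_r$ by its limit as $h\downarrow0$, which is $\chi^{-r}E_t[\,|C_1|\cdots|C_r|;\ C_1,\dots,C_r\text{ distinct}]$.

\begin{lemma}\label{arms}
For $r\le3$, the quantity $D_r(K;b_1,\dots,b_r)$ has a limit as $(t,h)\to(t_c,0)$ with $t<t_c$ and $h\ge0$.
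\end{lemma}

\begin{proof}
It suffices to treat $h>0$. The case $r=1$ is \eqref{offK}. For $r\le2$, adding one vertex $x$ to $K$ changes $D_r$ by at most $\ell(x)$, where $\ell(x)=\tau(x-b_1)$ for $r=1$ and
\[
\ell(x)=\tau(x-b_1)+\tau(x-b_2)+\tau^{*2}(x-b_1)\tau^{*2}(x-b_2)
\]
for $r=2$. Indeed, deleting $x$ destroys the event only if one of the connections to $\G$ passes through $x$. It creates the event only if $\{b_1\lr x,\,b_1\lr\G\}\circ\{b_2\lr x,\,b_2\lr\G\}$ occurs. The bound then follows from the BK inequality and \eqref{tree}. By \eqref{T}, \eqref{theta} and H\"older's inequality,
\begin{equation}\label{dom}
\sum_x\ell(x)\tau^{*2}(x-b)<\infty\qquad\text{for every }b .
\end{equation}

Suppose the lemma holds for some $r\le2$, and put $b=b_{r+1}$. Conditioning on $C_{r+1}$, we find
\[
D_{r+1}(K;b_1,\dots,b_r,b)=M^{-1}E_{t,h}\big[D_r(K\cup C_{r+1};b_1,\dots,b_r);\ b\lr\G\off K\big].
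\]
Replace $C_{r+1}$ on the right by the cluster $C^R$ of $b$ in $\La_R\setminus K$. As $C^R$ takes finitely many values, the new expression converges by \eqref{offK} and the induction hypothesis. The error is at most
\[
\sum_x\ell(x)\,M^{-1}P_{t,h}(x\in C_{r+1}\setminus C^R,\ b\lr\G\off K).
\]
By \eqref{tree}, its terms are dominated by those of \eqref{dom}. For fixed $x$ and large $R$, the event $x\in C_{r+1}\setminus C^R$ forces $x$ and $b$ to reach $\partial\La_R$ in different clusters of $\La_R\setminus K$. Apply \eqref{offK} to this local event and let $R\to\infty$. The limit is at most the $\mu$-measure of having two infinite clusters off $K$. This is zero by Lemma \ref{basic} and the product property. Thus the error vanishes in the iterated limit.
\end{proof}

Define
\[
V=\frac{2d}{1-t_c}\lim D_2(\emptyset;0,\mathbf e),\qquad T(t,h)=M^2D_2(\emptyset;0,\mathbf e).
\]
Apply Russo's formula to $\{0\lr\G\}$, and translate the pivotal edge to the origin. Using the symmetries of the lattice, we obtain
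\begin{equation}\label{russo}
\partial_tM=\frac{2d}{1-t}E_t\big[|C(0)|e^{-h|C(0)|}(1-e^{-h|C(\mathbf e)|});\ 0\not\lr\mathbf e\big]=\frac d{1-t}\,\partial_hT .
\end{equation}
The terms of first order in $h$ give $\chi'=(V+o(1))\chi^2$ as $t\uparrow t_c$. Together with Proposition \ref{known}(1), this shows that
\begin{equation}\label{chi}
V>0,\qquad(t_c-t)\chi(t)\to\Ga:=1/V .
\end{equation}

\begin{lemma}\label{W}
The limit $W=\lim_{t\uparrow t_c}\chi_2(t)/\chi(t)^3$ exists and is finite.
\end{lemma}

\begin{proof}
Two vertices lie in the same {\em block} if they are equal or are joined by two edge-disjoint open paths. Let $\mathcal B$ be the block of $0$. We first check that
\begin{equation}\label{block}
E_{t_c}[|\mathcal B|^2]<\infty .
\end{equation}
Let $a_1,a_2,a_3$ lie in one block. Take two edge-disjoint paths from $a_1$ to $a_2$. Take also two edge-disjoint paths from $a_3$ to $a_1$, stopped at their first vertices $z,z'$ on the former two paths. If $z$ and $z'$ lie on the same one of these, then $\{a_1\lr a_2\}\circ\{a_2\lr a_3\}\circ\{a_3\lr a_1\}$ occurs. Otherwise six edge-disjoint paths join each $a_i$ to each of $z,z'$. The BK inequality bounds the left side of \eqref{block} by $\tau^{*3}(0)+\sum_z\tau^{*2}(z)^3$, which is finite.

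Now $\chi_2$ is the sum, over triples $(x_1,x_2,x_3)$ modulo translation, of the probability that they lie in one cluster. Contracting the blocks of this cluster gives a tree, in which the triple has a median block. If some $x_i$ belongs to the median block, the other two vertices are joined to it by paths that are edge-disjoint from it and from each other. This case contributes at most $3E_{t_c}[|\mathcal B|^2]\chi^2$.

Otherwise three distinct edges $(a_i,b_i)$, with $a_i$ in the median block, separate that block from the respective $x_i$. Closing them leaves four distinct clusters: one contains the block, and the others contain the pairs $\{b_i,x_i\}$. This operation is reversible. Translating $a_1$ to $0$, we obtain, with $h=0$,
\[
\frac{\chi_2}{\chi^3}=\Big(\frac t{1-t}\Big)^3E_t\Big[\sum_{a_2,a_3\in\mathcal B}\ \sum_{b_i\sim a_i,\ i\le3}D_3(C(0);b_1,b_2,b_3)\Big]+O(\chi^{-1}).
\]
For each finite value of $C(0)$, the integrand converges by Lemma \ref{arms}. The law of $C(0)$ converges in total variation because $\theta(t_c)=0$. The integrand is at most $(2d)^3|\mathcal B|^2$, which is uniformly integrable by \eqref{block} and monotonicity in $t$. Hence the expectation converges.
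\end{proof}

Put $m_\delta(x,y)=\delta^{-1}M(t_c+x\delta,y\delta^2)$.

\begin{proposition}\label{subeos}
We have $W>0$. For $x<0$ and $y>0$,
\begin{equation}\label{m}
\lim_{\delta\downarrow0}m_\delta(x,y)=m(x,y):=\frac{Vx+\sqrt{V^2x^2+2Wy}}W .
\end{equation}
\end{proposition}

\begin{proof}
Write $m_\delta=\sum_{j\ge1}c_{j,\delta}(x)y^j$, where $c_{j,\delta}(x)=(-1)^{j-1}\delta^{2j-1}\chi_j(t_c+x\delta)/j!$. Proposition \ref{known}(1) gives
\begin{equation}\label{coef}
|c_{j,\delta}(x)|\le C^j|x|^{1-2j}.
\end{equation}
So $m_\delta$ is holomorphic and bounded by $C|x|$ on the disc $|y|<cx^2$. On the same disc, $\delta^{-2}T(t_c+x\delta,y\delta^2)$ is holomorphic and bounded by $Cx^2$, since conditioning on $C(0)$ shows that $E_t[|C(0)|^i|C(\mathbf e)|^j;\ 0\not\lr\mathbf e]\le\chi_i\chi_j$. By Lemma \ref{arms},
\[
\frac d{1-t}\,\delta^{-2}T-\frac V2m_\delta^2\to0
\]
for real $y>0$. By Vitali's theorem, each of its Taylor coefficients tends to $0$, boundedly for $x$ in compact subsets of $(-\infty,0)$.

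Integrate \eqref{russo} in $x$ and compare coefficients. We see that each family $(c_{j,\delta})_\delta$ is locally equicontinuous, and that every joint subsequential limit $(c_j)$ satisfies \eqref{coef} and
\begin{equation}\label{ode}
c_j'=\frac V2(j+1)\sum_{i=1}^jc_ic_{j+1-i}\qquad\text{on }(-\infty,0).
\end{equation}
By \eqref{chi} and Lemma \ref{W}, $c_1=1/(V|x|)$ and $c_2=-Wc_1^3/2$. These conditions determine every $c_j$. Indeed, if two solutions agree below the index $j\ge3$, their difference $w$ at index $j$ solves $w'=(j+1)w/|x|$. So $w$ is a multiple of $|x|^{-j-1}$. As $1-2j<-j-1$, letting $x\to-\infty$ in \eqref{coef} forces $w=0$.

Let $m$ be the solution of $y=V|x|m+Wm^2/2$ that vanishes at $y=0$. Implicit differentiation gives $\partial_xm=Vm\partial_ym$, which is \eqref{ode}. Its $j$-th coefficient is a multiple of $|x|^{1-2j}$, and its first two coefficients are as above. Hence $m_\delta\to m$ for small $|y|$. Since $|m_\delta|\le C|y|/|x|$ for $\operatorname{Re}y>0$, Vitali's theorem extends the convergence to all $y>0$. If $W$ were zero, $m$ would be linear in $y$, contrary to the bound $m\le C\sqrt y$ from \eqref{Mbound}.
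\end{proof}

From now on we set
\begin{equation}\label{B}
B=2V/W .
\end{equation}
Section \ref{sec:theta} will show that this is the limit which defines $B$ in Theorem \ref{main}.

\section{Singularity of the Betti numbers}\label{sec:sing}
We start with the estimate that allows us to cross the threshold.

\begin{lemma}\label{strip}
There are a real neighborhood $U$ of $t_c$ and $c>0$ such that $M(\cdot,h)$ extends holomorphically to $\{t+i\eta:t\in U,\ |\eta|<c\sqrt h\}$, where $|M(t+i\eta,h)|\le2M(t,h)$. For $j\ge1$ and $t$ near $t_c$,
\begin{equation}\label{cauchy}
|\partial_t^jM(t,h)|\le
\begin{cases}
C_jh^{-j/2}(\sqrt h+|t-t_c|),&h\le1,\\
C_je^{-h/2},&h\ge1 .
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $q_n(t)=P_t(|C(0)|>n)$, so that
\[
M(t,h)=(1-e^{-h})\sum_{n\ge0}e^{-hn}q_n(t).
\]
Exploring the cluster one edge at a time decides whether $|C(0)|>n$ within $2dn$ steps. Thus $q_n(t)$ is a sum of terms $t^a(1-t)^b$ with $a+b\le2dn$. We have $|t+i\eta|\le te^{\eta^2/(2t^2)}$, and similarly for $1-t$. It follows that
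\[
|q_n(t+i\eta)|\le e^{C\eta^2n}q_n(t).
\]
When $C\eta^2\le h/2$, the series therefore converges uniformly, and its modulus is at most $2M(t,h/2)\le2M(t,h)$. For $h\ge1$, the terms with $n\ge1$ sum to at most $Ce^{-h/2}$ in modulus, while $q_0=1$. Cauchy's estimates and \eqref{Mbound} give \eqref{cauchy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eos}]
Fix $y>0$. By Lemma \ref{strip} and \eqref{Mbound}, the functions $m_\delta(\cdot,y)$ are holomorphic and uniformly bounded, for small $\delta$, on any bounded part of the strip $|\operatorname{Im}x|<c\sqrt y$. They converge on the negative axis by Proposition \ref{subeos}. By Vitali's theorem they converge throughout the strip, together with their derivatives. The right side of \eqref{m} is real analytic on $\R$, so \eqref{m} holds for every real $x$. In view of \eqref{chi} and \eqref{B}, this is the assertion.
\end{proof}

The next lemma is close to the result of \cite{yz}. We prove it here under \eqref{T} alone.

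\begin{lemma}\label{left}
The restriction of $\kappa$ to $[0,t_c]$ is $C^3$.
\end{lemma}

\begin{proof}
Let $I_n$ be the indicator that $0$ and $\mathbf e$ are connected in $\La_n$ without using the edge between them. Put $\psi_n(t)=E_t[I_n]$ and $\psi=\lim\psi_n$. Opening an edge lowers $\beta_0$ by one unless its endpoints are already connected. Russo's formula in $\La_n$ and bounded convergence therefore give $\kappa(t)=1-d\int_0^t(1-\psi(s))\,ds$. It suffices to show that $\psi_n''$ converges uniformly on $[0,t_c]$.

We have $\psi_n''=\sum_{f\ne g}E_t[\nabla_f\nabla_gI_n]$, where $\nabla_f$ is the difference between the values with the edge $f$ open and closed. If $\nabla_f\nabla_gI_n=1$, then a path from $0$ to $\mathbf e$ passes through $f$ and $g$ and is otherwise open. So, for some order of the edges and labeling of their endpoints,
\[
\{0\lr f^-\}\circ\{f^+\lr g^-\}\circ\{g^+\lr\mathbf e\}
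\]
occurs. If $\nabla_f\nabla_gI_n=-1$, then each of $f,g$ joins the two clusters of $0$ and $\mathbf e$ obtained when both are closed. So, for some labeling,
\[
\{0\lr f^-,\ 0\lr g^-\}\circ\{\mathbf e\lr f^+,\ \mathbf e\lr g^+\}
\]
occurs. By the BK inequality, the $P_{t_c}$-probabilities of these increasing events sum over $f,g$ to at most $C\tau^{*3}(0)$ and $C\sum_z\tau^{*2}(z)^3$, respectively. This is a summable majorant, independent of $n$ and of $t\le t_c$.

For fixed $f,g$, the variable $\nabla_f\nabla_gI_n$ equals its limit unless one of $0,\mathbf e,f^\pm,g^\pm$ is connected to $\partial\La_n$. Since $\theta(t_c)=0$, each term converges uniformly on $[0,t_c]$, and hence so does the sum.
\end{proof}

\begin{proof}[Proof of \eqref{exp0} and \eqref{exp1}]
We have $\kappa(t)=\int_0^\infty(1-M(t,h))\,dh$. By \eqref{cauchy} we may differentiate once under the integral sign, which gives
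\[
\kappa'(t_c+x\delta)=-\delta^2\int_0^\infty\partial_xm_\delta(x,y)\,dy .
\]
Apply to both sides the third difference in the variable $x$,
\[
\mathcal Df=f(1)-3f(0)+3f(-1)-f(-2),
\]
which annihilates quadratic polynomials. By \eqref{cauchy} with $j=1$ and $j=4$, the function $|\mathcal D\partial_xm_\delta(\cdot,y)|$ is at most $Cy^{-1/2}$ for $y\le1$ and at most $Cy^{-3/2}$ for $1\le y\le\delta^{-2}$. Its integral over $y\ge\delta^{-2}$ is $O(\delta)$. The proof of Theorem \ref{eos} showed that $\partial_xm_\delta\to\partial_xm$, so dominated convergence yields
\[
\lim_{\delta\downarrow0}\delta^{-2}\,\mathcal D\kappa'(t_c+\cdot\,\delta)=-\int_0^\infty\mathcal D\partial_xm(\cdot,y)\,dy .
\]
From \eqref{m} we compute
\[
\int_0^Y\partial_xm(x,y)\,dy=\frac{VY}W+\frac{V^2x}{W^2}\sqrt{V^2x^2+2WY}-\frac{V^3}{W^2}\,x|x| .
\]
The third difference of the first two terms tends to $0$ as $Y\to\infty$, and $\mathcal D(x|x|)=2$. The limit above is thus $2V^3/W^2=B^2/(2\Ga)$. On the other hand, Lemma \ref{left} and $\mathcal D\Pi'(t_c+\cdot\,\delta)=0$ give
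\[
\mathcal D\kappa'(t_c+\cdot\,\delta)=\kappa'(t_c+\delta)-\Pi'(t_c+\delta)+o(\delta^2).
\]
This proves \eqref{exp1} for $t>t_c$. For $t\le t_c$ it follows from Lemma \ref{left}. Integrating it gives \eqref{exp0}.
\end{proof}

\section{Density of the infinite cluster}\label{sec:theta}
It remains to prove that $\theta(t_c+\e)/\e\to B$, with $B$ given by \eqref{B}. Throughout this section $t=t_c+\e$ and $\e\downarrow0$. Since $\theta(t)\le M(t,y\e^2)$ and $m(1,y)\downarrow B$ as $y\downarrow0$, the upper bound follows from \eqref{m}. For the lower bound, we must show that clusters much larger than $\e^{-2}$ are typically infinite.

\begin{lemma}\label{survive}
For disjoint finite vertex sets $A$ and $K$,
\[
P_t(A\not\lr\infty\off K)\le e^{-8\e u_K(A)}.
\]
\end{lemma}

\begin{proof}
Explore the cluster of $A$ off $K$ under $P_t$, examining at each step an edge from a reached vertex to an unreached one. Let $\xi$ be the $\mu$-measure of the event that $A\lr\infty$ off $K$ once the examined edges are set to their observed states. Initially $\xi=u_K(A)$, and $\xi=0$ if the exploration ends.

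By the product property, an edge observed in the state $\omega\in\{0,1\}$ changes $\xi$ by $\Delta(\omega-t_c)$, where $\Delta$ is the measure of the event that this edge is pivotal. Pivotality requires the unreached endpoint to be connected to infinity through unexamined edges, so $0\le\Delta\le1$. By Hoeffding's lemma, conditionally on the past,
\[
E_t\big[e^{-8\e\Delta(\omega-t_c)}\big]\le e^{-8\e^2\Delta+8\e^2\Delta^2}\le1 .
\]
Thus $e^{-8\e\xi}$ is a bounded supermartingale, and the lemma follows.
\end{proof}

Let $s=t_c-\e$ and $\e'=2\e/(1-s)$. Realize $P_t$ as the union of a configuration with law $P_s$ and an independent set of {\em extra} edges of density $\e'$. For $j\ge0$, let $K_j$ be the set of vertices that can be reached from $0$ using at most $j$ extra edges. Let $A_j$ be the set of vertices outside $K_j$ joined to it by an extra edge, and put $K_{-1}=\emptyset$ and $A_{-1}=\{0\}$.

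The set $K_j\setminus K_{j-1}$ is the $P_s$-cluster of $A_{j-1}$ off $K_{j-1}$. Given the exploration up to $K_j$, the edges from $K_j\setminus K_{j-1}$ to the complement of $K_j$ are extra independently with probability $\e'$, and no other extra edge leaves $K_j$. Given $(K_i,A_i)_{i\le j}$, the configuration off $K_j$ has law $P_t$. Fix $0<y\le1$, let $h=y\e^2$, and put
\[
Y_j=M(t,h)^{-1}\sum_{b\in A_j}P_{t,h}(b\lr\G\off K_j),
\]
where $K_j$ is treated as a fixed set inside the probability.

\begin{lemma}\label{capacity}
For fixed $j\ge0$, we have $E|K_j|\le C_j/\e$ and $E[(Y_j-u_{K_j}(A_j))_+]\to0$.
\end{lemma}

\begin{proof}
Let $J$ be the indicator of the neighbors of $0$. By the BK inequality,
\[
P(x\in K_j)\le g(x),\qquad g=\tau_s+\tau_s*\rho,\qquad\rho=\sum_{i=1}^j(\e'J*\tau_s)^{*i}.
\]
Proposition \ref{known}(1) gives $\|\rho\|_1\le C_j$, $\|\rho\|_\infty\le C_j\e$ and $\|g\|_1\le C_j/\e$. In particular $E|K_j|\le C_j/\e$ and $E|A_j|\le C_j$. Both $\rho$ and $\e\tau_s$ have bounded sums and vanishing suprema. Since $\tau^{*3}$ is bounded and tends to $0$ at infinity,
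\begin{equation}\label{spread}
\|\rho*\tau^{*3}\|_\infty\to0,\qquad\|\e\tau_s*\tau^{*3}\|_\infty\to0 .
\end{equation}

Fix $R$, and in the term of $Y_j$ indexed by $b$ replace $K_j$ by $K_j\cap(b+\La_R)$. This only increases the term. The new set has finitely many possible shapes, so \eqref{offK} applies uniformly. Using \eqref{ulip}, and then inclusion--exclusion with \eqref{upair}, we get
\[
Y_j-u_{K_j}(A_j)\le o(1)|A_j|+\sum_{b\in A_j}\ \sum_{x\in K_j\setminus(b+\La_R)}\tau(x-b)+\sum_{b\ne b'\in A_j}\tau^{*2}(b-b'),
\]
with a deterministic $o(1)$. The tree-graph argument gives
\[
P(a,x\in K_j)\le\sum_vg(v)g(a-v)g(x-v).
\]
By \eqref{spread}, the expectation of the middle term is therefore at most
\[
\e'\|g\|_1\sum_{z\notin\La_R}(J*g*g)(z)\tau(z)\le C_j\sum_{z\notin\La_R}\tau^{*2}(z)\tau(z)+o(1),
\]
and that of the last term is at most
\[
\e'^2\|g\|_1\,(J*J*g*g*\tau^{*2})(0)\le C_j\|\e\tau_s*\tau^{*3}\|_\infty=o(1).
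\]
Letting $R\to\infty$ and using \eqref{T} finishes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
With $K_j$ and $A_j$ treated as fixed sets, put
\[
Q_j=P_{t,h}(A_j\lr\G\off K_j),\qquad\Theta_j=P_t(A_j\lr\infty\off K_j).
\]
By \eqref{Mbound}, $M(t,h)\le C_0\e$ with a constant $C_0\ge4$ independent of $y\le1$. For small $\e$, the Harris inequality gives $1-Q_j\ge e^{-2C_0\e Y_j}$. With $a=4/C_0$, Lemma \ref{survive} then implies
\begin{equation}\label{compare}
1-\Theta_j\le(1-Q_j)^a+8\e\,(Y_j-u_{K_j}(A_j))_+ .
\end{equation}

Fix $0<\eta<B/2$. We choose constants $N$, $L$ and $y$ in this order, and the estimates below hold for all sufficiently small $\e$. First, for any $y'>0$,
\[
P_t(|C(0)|\ge N\e^{-2})\le\frac{M(t,y'\e^2)}{1-e^{-y'N}} .
\]
By \eqref{m}, we can take $y'$ small and then $N$ large so that this is at most $(B+\eta)\e$. Let $\sigma$ be the first $j$ with $|K_j|\ge N\e^{-2}$. Then
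\begin{equation}\label{sigma}
P(\sigma<\infty)\le(B+\eta)\e .
\end{equation}

Second, let $h_1=y_1\e^2$ and $G_j=|K_j\setminus K_{j-1}|$. Since $Ge^{-h_1G}\le(1-e^{-h_1G})/h_1$,
\[
E\big[|A_j|e^{-h_1G_j}\mid(K_i,A_i)_{i<j}\big]\le\frac{2d\e'M(t_c,h_1)}{h_1}\,|A_{j-1}|\le\frac12|A_{j-1}|
\]
if the constant $y_1$ is large, by Proposition \ref{known}(2). Iterating gives $E[|A_L|;\ \sigma>L]\le e^{y_1N}2^{-L}$. We choose $L$ so that this is at most $\eta/C_0$.

Third, by Lemma \ref{capacity} we can choose $y$ so that $hE|K_L|\le\eta\e$.

If $0\lr\G$, then either $K_L$ meets $\G$, or $\sigma>L$ and $A_L\lr\G$ off $K_L$, or $\sigma\le L$ and $A_\sigma\lr\G$ off $K_\sigma$. Each of the first two events has probability at most $\eta\e$. Since $m(1,y)>B$, we have $M(t,h)\ge B\e$, and therefore
\[
P(\sigma\le L)\ge E[Q_\sigma;\ \sigma\le L]\ge(B-2\eta)\e .
\]
Together with \eqref{sigma}, this gives $E[1-Q_\sigma;\ \sigma\le L]\le3\eta\e$. By \eqref{compare}, H\"older's inequality and Lemma \ref{capacity} for $j\le L$,
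\[
E[1-\Theta_\sigma;\ \sigma\le L]\le(3\eta)^a(B+\eta)^{1-a}\e+o(\e).
\]
It follows that
\[
\theta(t)\ge E[\Theta_\sigma;\ \sigma\le L]\ge\big(B-2\eta-(3\eta)^a(B+\eta)^{1-a}-o(1)\big)\e .
\]
Letting $\eta\downarrow0$ gives $\theta(t_c+\e)/\e\to B$. This identifies the constant \eqref{B}, and completes the proofs of Theorems \ref{main} and \ref{eos}.
\end{proof}

\section{Conclusions}\label{sec:concl}
For $d\ge11$ and $k\in\{1,d-1\}$, we have shown that the limiting Betti numbers locate the percolation threshold as their only singular point. An explicit expression of the kind sought in \cite{ht} cannot be analytic across this point, and \eqref{exp0} gives its singular part to leading order.

Several questions remain. Our argument does not settle the Sykes--Essam problem for $2\le d\le10$. For $7\le d\le10$ it reduces the problem to \eqref{T}, whereas for $d\le6$ that condition is expected to fail and a different method is needed. The expansions \eqref{exp0} and \eqref{exp1} are taken at $t_c$, and we have not shown that $\kappa''(t)$ and $\kappa'''(t)$ converge as $t\downarrow t_c$. Finally, the models with $2\le k\le d-2$ have no comparable description by clusters and are not treated here.

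\end{document}
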